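\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\wt}{wt}

\newtheorem{dfn}{Definition}[section]
\newtheorem{pro}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{rem}[dfn]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\Large A holomorphic vertex operator algebra is rational\\
modulo almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every holomorphic vertex operator algebra has a unimodular
form over a finitely generated ring, all of whose reductions are rational
and holomorphic. The corresponding statement fails for all but at most
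three Virasoro minimal models.
\end{abstract}

\section{Introduction}
Let $V$ be a holomorphic vertex operator algebra over $\C$, that is, a
rational and $C_2$-cofinite one of CFT type whose only irreducible module
is $V$. Then $V$ is defined over a finitely generated ring, so it can be
reduced modulo all but finitely many primes. We prove that for {\it almost
all primes} the reduction is again simple, rational and holomorphic
(Theorem \ref{main}). For general rational vertex operator algebras this is
false: with at most three exceptions, every Virasoro minimal model has a
non-rational reduction at a set of primes of positive density (Theorem
\ref{minimal}).

The question comes from modular moonshine, which requires a form of the
moonshine module $V^\natural$ that is unimodular in every weight. Such forms
were found for unimodular lattice vertex operator algebras by Borcherds
\cite{B1} (see also \cite{DG}), for $V^\natural$ over $\Z[1/2]$ by Borcherds
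and Ryba \cite{BR}, and for $V^\natural$ over $\Z$ by Carnahan \cite{C}. Dong
and Ren extended Zhu's theory to arbitrary fields \cite{DR1}. Away from a few
small characteristics, rationality is known for $L(1/2,0)$ \cite{DR2} and for
framed vertex operator algebras \cite{DLR}. Recently Griffin \cite{G} gave
criteria for rationality over an arbitrary field and studied Virasoro vertex
algebras. To our knowledge, all earlier results that produce unimodular forms
or rational reductions depend on an explicit construction of $V$, and the
problem was open for a general holomorphic $V$. The difficulty is that each
weight space has its own discriminant, and infinitely many discriminants may
involve infinitely many primes.

Our starting point is the method by which Abe \cite{A} proved the
rationality of $V_{\Z\alpha}^+$. There the semisimplicity of Zhu's algebra
determines the possible lowest weight vectors, and the eigenvalues of $L(0)$
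rule out most extensions. In the remaining case one shows that $L(-1)$ kills
the vectors of weight zero, so that they generate copies of the vacuum
module, and one finishes with the dual statement. In characteristic $p$ the
operator $L(0)$ sees degrees only modulo $p$, so this method reaches only the
degrees below $p$. We show that these degrees suffice, provided that the
invariant bilinear form remains nondegenerate modulo $p$ in all weights.

The main step is therefore a finite test for unimodularity, similar in spirit
to Sturm's bound for modular forms \cite{St}. If $V$ has central charge $c$
and $2$ is invertible, then a form of $V$ which is unimodular in weights at
most $c/2+12$ is unimodular in all weights (Theorem \ref{unimod}). For the
proof we regard $V$ as the twisted sector of the permutation orbifold of
$V\otimes V$. The locality of the twist field then factors the identity map
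of a weight space of $V$ through lower weight spaces of $V\otimes V$, with
only powers of $2$ in the denominators. Treating this twist field as a local
field is an idea which Witten \cite{Wi} used to compute partition functions,
and divided powers of Virasoro operators were used by Borcherds \cite{B2}.
The negative result rests on the denominators of hypergeometric series
(cf.\ \cite{FGM}). Reducible Weyl modules for affine Lie algebras in
characteristic $p$ were found by Lai \cite{La}.

Section \ref{S2} collects what we need on forms, on modules over a field and
on the permutation orbifold. Section \ref{S3} proves the test for
unimodularity. We construct the form in Section \ref{S4.1}, prove the
rationality of its reductions in Section \ref{S4.2}, and treat the minimal
models in Section \ref{S4.3}.

We write $\N=\{0,1,2,\dots\}$, and $X^{(j)}=X^j/j!$ for an operator $X$.

\section{Preliminaries}\label{S2}
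Let $V=\bigoplus_{n\in\N}V_n$ be a vertex operator algebra over $\C$ with
$V_0=\C\1$ and with a nondegenerate invariant bilinear form, normalized by
$(\1,\1)=1$. This form is symmetric. We write
$Y(a,z)=\sum_n a(n)z^{-n-1}$ and $L(n)=\omega(n+1)$. A holomorphic vertex
operator algebra has such a form, and its central charge lies in $8\N$
(\cite{Z}, \cite{DM}).

\subsection{Forms of a Vertex Operator Algebra}\label{S2.1}
Let $\rho(t)=\tau_1t+\tau_2t^2+\cdots$ with $\tau_1$ invertible. Write
$\rho(t)=\tau_1\exp(\sum_{k\ge1}c_kt^{k+1}\partial_t)\,t$, and set
$$\Gamma(\rho)=\tau_1^{L(0)}\exp\Big(\sum_{k\ge1}c_kL(k)\Big).$$
Then $\Gamma(\rho_1\circ\rho_2)=\Gamma(\rho_1)\Gamma(\rho_2)$, and Huang's
formula
\begin{equation}\label{huang}
\Gamma(\rho)Y(a,z)b=Y(\Gamma(\rho_z)a,\rho(z))\,\Gamma(\rho)b,
\qquad \rho_z(t)=\rho(z+t)-\rho(z),
\end{equation}
holds (\cite{H}, \cite[Chapter 6]{FB}). Put
$$\theta_z=\Gamma\big((z+t)^{-1}-z^{-1}\big)=e^{zL(1)}(-z^{-2})^{L(0)}.$$
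Invariance of the bilinear form means that
$(Y(a,z)u,v)=(u,Y(\theta_za,z^{-1})v)$. For $a\in V_n$, let $a^\dagger$ be
the constant term of $Y(\theta_za,z^{-1})$. It is adjoint to $a(-1)$ and
lowers weights by $n$, so
\begin{equation}\label{dagger}
a^\dagger b=(a,b)\1\qquad(a,b\in V_n).
\end{equation}

From now on $R$ denotes a subring of $\C$ which contains $1/2$.

\begin{dfn}\label{form}
An {\rm $R$-form} of $V$ is a graded $R$-submodule
$V_R=\bigoplus_nV_{R,n}$ which spans $V$ over $\C$ and satisfies:

$(1)$ $V_{R,0}=R\1$, $\omega\in V_R$, and $a(n)b\in V_R$ for $a,b\in V_R$
and $n\in\Z$;

$(2)$ $\Gamma(\rho)V_R\subset V_R[\tau_1^{\pm1},\tau_2,\dots]$, where the
$\tau_i$ are indeterminates.

\noindent
We call $V_{R,n}$ {\rm unimodular} if there are finitely many
$e_i,e^i\in V_{R,n}$ with $v=\sum_i(v,e_i)e^i$ for all $v\in V_n$. We call
$V_R$ unimodular if every $V_{R,n}$ is.
\end{dfn}

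By (\ref{huang}), it is enough to check (2) on generators of $V_R$ as a
vertex algebra over $R$. By (\ref{dagger}), we have $(V_R,V_R)\subset R$.
If $V_{R,n}$ is unimodular, then it is projective of rank $\dim V_n$, the
bilinear form on it is perfect, and
\begin{equation}\label{selfdual}
V_{R,n}=\{\,v\in V_n\mid (v,V_{R,n})\subset R\,\}.
\end{equation}
The $R$-span of the tensors of vectors of two forms is a form of the tensor
product. It is unimodular up to a given weight if both factors are. We set
$$C(V_R)=\mathrm{span}_R\{\,a(-k)b\mid a,b\in V_R,\ k\ge2\,\}.$$

\begin{lem}\label{lattice}{\rm(\cite{B1}, \cite{DG})}
Let $\Lambda$ be a positive definite even unimodular lattice. Over $R$, the
vectors $e^\alpha$ $(\alpha\in\Lambda)$ generate a unimodular form of
$V_\Lambda$. It contains $\alpha(-1)\1$ for all $\alpha\in\Lambda$.
\end{lem}

Here condition (2) holds because the generators $e^\alpha$ are primary.

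\subsection{Modules and Zhu's Algebra over a Field}\label{S2.2}
Let $V_R$ be a unimodular form, let $R\to F$ be a homomorphism to a field,
and put $V_F=F\otimes_RV_R$. An {\it admissible $V_F$-module} is a graded
$F$-space $M=\bigoplus_{n\in\N}M_n$ with operators $a(j)$, linear in
$a\in V_F$ and of degree $\wt(a)-j-1$, such that $\1(j)=\delta_{j,-1}$ and
\begin{equation}\label{borch}
\begin{split}
&\sum_{i\ge0}\binom ri(a(t+i)b)(r+s-i)\\
&\quad=\sum_{i\ge0}(-1)^i\binom ti
\big(a(r+t-i)b(s+i)-(-1)^tb(s+t-i)a(r+i)\big)
\end{split}
\end{equation}
for all $r,s,t\in\Z$. The case $t=0$ is the commutator formula, and the case
$r=0$ is the iterate formula. We call $V_F$ {\it rational} if every
admissible module is a direct sum of irreducible graded submodules.

Let $\Omega(M)$ be the space of vectors killed by all $a(j)$ of negative
degree, and let $o(a)=a(\wt(a)-1)$, extended linearly. Let $O(V_F)$ be the
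span of the vectors
$$a\circ_kb=\sum_{i\ge0}\binom{\wt(a)}{i}a(i-k)b\qquad(k\ge2),$$
with $a,b$ homogeneous, and define $O(V_R)$ in the same way. Zhu's algebra is
$A(V_F)=V_F/O(V_F)$ (\cite{Z}, \cite{DR1}). If $V$ is holomorphic, then
$A(V)=\C$ by \cite{Z}.

\begin{lem}\label{zhu}
Suppose that $V_F=F\1+O(V_F)$. Let $a\in V_F$ be homogeneous of positive
weight. Then $a\in O(V_F)$, and $o(a)\Omega(M)=0$ for every admissible
module $M$.
\end{lem}
\begin{proof}
Taking $r=\wt(a)$, $t=-k$ and $s=\wt(b)+k-2$ in (\ref{borch}), we see that
$o(x)\Omega(M)=0$ for every $x=a\circ_kb$. Now write a homogeneous vector
$a$ of positive weight as $\lambda\1+x$ with $x\in O(V_F)$. Since
$\1\in\Omega(V_F)$ and $o(a)\1=0$, we get $\lambda=0$.
\end{proof}

\begin{lem}\label{dual}
If $M$ is an admissible $V_F$-module, then so is $M'=\bigoplus_nM_n^*$, with
$\langle Y(a,z)\lambda,x\rangle=\langle\lambda,Y(\theta_za,z^{-1})x\rangle$.
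\end{lem}

Over $\C$ this is \cite[Theorem 5.2.1]{FHL}. The proof given there uses only
the Jacobi identity on $M$ and the conjugation formulas (\ref{huang}) for
M\"obius transformations. These hold in $V_R$ and hence in $V_F$. See also
\cite{LM}.

\subsection{The Permutation Orbifold}\label{S2.3}
In this subsection $V$ is holomorphic and $c$ is a positive multiple of $16$.
Put $m=c/8$. Let $g$ be the transposition of $U=V\otimes V$, and let $U^+$ be
its fixed point subalgebra. Write $z=y^2$, and set
$$\Delta_y=\Gamma\big(y(1+t/y^2)^{1/2}-y\big).$$

\begin{thm}\label{bdm}{\rm(\cite{BDM})}
The space $T=V$ is the irreducible $g$-twisted $U$-module, with
$$Y_T(a\otimes\1,z)=Y(\Delta_ya,y),\qquad
Y_T(\1\otimes a,z)=Y(\Delta_{-y}a,-y).$$
The Virasoro operators of $U$ act on $T$ as
$\frac12L(2n)+\frac{c}{16}\delta_{n,0}$.
\end{thm}

Thus $V_n$ has weight $(m+n)/2$ in $T$, and the translation operator of $T$
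is
$$D=L(-2)/2.$$
The lowest weight of $T$ is the positive integer $m/2$, so the cyclic
orbifold construction applies to $(U,g)$ and gives the following.

\begin{thm}\label{ems}{\rm(\cite[Section 5]{EMS})}
The space $T^0=\bigoplus_{n\ \mathrm{even}}V_n$ is an irreducible
$U^+$-module. The $U^+$-module $\A=U^+\oplus T^0$ has the structure of a
holomorphic vertex operator algebra extending $U^+$, which is $\Z_2$-graded
by this decomposition.
\end{thm}

Let $\sigma\in T^0$ be the vacuum of $V$, regarded as a vector of $\A$. It
spans the lowest weight space of $T^0$, so it is primary and is not isotropic
for the invariant form of $\A$. After rescaling the product
$T^0\times T^0\to U^+$, we may assume that
\begin{equation}\label{sigma}
\sigma(m-1)\sigma=\1\otimes\1,\qquad\sigma(j)\sigma=0\quad(j\ge m).
\end{equation}
In what follows $Y(\sigma,z)$ is the vertex operator in $\A$, while
$(\ ,\ )$ is the bilinear form of $V$ or the product form of $U$.

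\begin{lem}\label{adjoint}
For $v\in T^0$ and $x\in U^+$, we have
$(Y(\sigma,z)v,x)=z^{-m}(v,Y(\sigma,z^{-1})x)$.
\end{lem}
\begin{proof}
Both $\theta_y\Delta_y$ and $\Delta_{1/y}\theta_z$ are equal to
$\Gamma\big((z+t)^{-1/2}-z^{-1/2}\big)$. Hence the isomorphism $T\to T'$
defined by the form of $V$ intertwines the vertex operators of $a\otimes\1$,
and likewise those of $\1\otimes a$. These vectors generate $U$, so the form
of $V$ is $U^+$-invariant on $T^0$.

Let $\langle\ ,\ \rangle$ be the normalized invariant form of $\A$. On $U^+$
it agrees with $(\ ,\ )$. On the irreducible module $T^0$ it is a multiple of
$(\ ,\ )$, and by (\ref{sigma}) the factor is
$\langle\sigma,\sigma\rangle=(-1)^{m/2}$. Since $\sigma$ is primary of weight
$m/2$, the assertion is the invariance of $\langle\ ,\ \rangle$.
\end{proof}

\section{Unimodularity of Forms of Holomorphic\\ Vertex Operator
Algebras}\label{S3}
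This section is devoted to the following theorem.

\begin{thm}\label{unimod}
Let $V$ be holomorphic of central charge $c$, and put $d=c/2+12$. Let $V_R$
be an $R$-form such that $V_{R,n}$ is unimodular for $n\le d$. Then $V_R$ is
unimodular, and $V_{R,n}\subset C(V_R)$ for all $n>d$.
\end{thm}

Up to Proposition \ref{step} we assume that $c$ is a positive multiple of
$16$, and we use the notation of Section \ref{S2.3}. We fix an $R$-form
$V_R$, write $U_R$ for the resulting form of $U$, and set
$$\widehat V_n=\sum_{j\ge0}D^{(j)}V_{R,n-2j}.$$

\begin{lem}\label{hat}
We have $(\widehat V_n,\widehat V_n)\subset R$. In particular,
$\widehat V_n=V_{R,n}$ if $V_{R,n}$ is unimodular.
\end{lem}
\begin{proof}
The adjoint of $D$ is $E=L(2)/2$, and
$e^{\tau E}=\Gamma(t(1-\tau t^2)^{-1/2})$. This series has coefficients in
$\Z[1/2][\tau]$, so every $E^{(i)}$ preserves $V_R$. The operators $E$,
$-L(0)-c/8$ and $-D$ form an $\mathfrak{sl}_2$-triple, and the middle one has
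integral eigenvalues. By the commutation formula for divided powers in
$U(\mathfrak{sl}_2)$, the vector $E^{(i)}D^{(j)}b$ is, for homogeneous $b$, a
$\Z$-linear combination of the vectors $D^{(j-l)}E^{(i-l)}b$. Hence for
homogeneous $a,b\in V_R$ the number $(D^{(i)}a,D^{(j)}b)$ is a $\Z$-linear
combination of the numbers $(E^{(j-l)}a,E^{(i-l)}b)\in R$. The second
assertion follows from (\ref{selfdual}).
\end{proof}

\begin{lem}\label{stable}
If $V_{R,n}$ is unimodular for all $n\le N-2$, then
$D^{(j)}C(V_R)_{N-2j}\subset C(V_R)_N$ for all $j\ge0$.
\end{lem}
\begin{proof}
For $a\in V_{R,w}$, write
$Y_T(a\otimes\1,z)=\sum_{e\in\Z}a\langle e\rangle z^{e/2-w}$, so that
$a\langle e\rangle V_n\subset V_{n+e}$. By Definition \ref{form} (2) and
homogeneity, $\Delta_ya=\sum_{i=0}^wa_iy^{-w-i}$ with $a_i\in V_{R,w-i}$ and
$a_0=2^{-w}a$. Therefore
$$a\langle e\rangle=\sum_{i=0}^wa_i(w-i-e-1).$$
By induction on $w$, it follows that $C(V_R)$ is spanned by the vectors
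$a\langle e\rangle b$ with $a,b\in V_R$ homogeneous and $e>\wt(a)\ge1$.

Since $[D,Y_T(a\otimes\1,z)]=\partial_zY_T(a\otimes\1,z)$, we have
$$D^{(j)}a\langle e\rangle b=\sum_{i=0}^j\binom{e/2+i-w}{i}
a\langle e+2i\rangle D^{(j-i)}b.$$
The binomial coefficients lie in $\Z[1/2]$. Suppose that the left side has
weight $N$ and $e>w\ge1$. Then $D^{(j-i)}b$ has weight at most $N-2$, so it
lies in $V_R$ by Lemma \ref{hat}. Hence the right side lies in $C(V_R)$.
\end{proof}

For $x\in U_k$, define vectors $x[n]\in V_n$ by
$Y_T(x,z)\sigma=\sum_{n\ge0}x[n]z^{n/2-k}$. If $x\in U^+_k$, then only even
$n$ occur, and skew symmetry in $\A$ gives
\begin{equation}\label{skew}
Y(\sigma,z)x=e^{zD}\sum_{n\ \mathrm{even}}(-z)^{n/2-k}x[n].
\end{equation}

\begin{lem}\label{comp}
Let $x\in U_{R,k}$. Then $x[n]\in V_R$ for all $n$, and $x[n]\in C(V_R)$
for $n>k$.
\end{lem}
\begin{proof}
We may take $x=a\otimes b$ with $a,b\in V_R$. With $z_1=y_1^2$, Theorem
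\ref{bdm} gives
$$Y_T(a\otimes\1,z_1)Y_T(\1\otimes b,z)\sigma
=e^{-yL(-1)}Y(\Delta_{y_1}a,y_1+y)\Delta_{-y}b.$$
Each weight component is a rational function which is regular at $y_1=y$. By
associativity for twisted modules,
$$Y_T(a\otimes b,z)\sigma=e^{-yL(-1)}Y(\Delta_ya,2y)\Delta_{-y}b.$$
Hence $x[n]$ is an $R$-linear combination of vectors $L(-1)^{(i)}a'(j)b'$,
where $a',b'\in V_R$ and $\wt(a')+\wt(b')\le k$. These lie in $V_R$, because
$L(-1)^{(i)}u=u(-i-1)\1$. If $n>k$, then $i\ge1$ or $j\le-2$, and in both
cases the vector lies in $C(V_R)$.
\end{proof}

Let $N$ be even and $v\in V_N\subset T^0$. Define $x_k(v)\in U_k^+$ by
$$Y(\sigma,z)v=\sum_{k\ge0}x_k(v)z^{k-N/2-m}.$$
The next identity recovers $v$ from the vectors $x_k(v)$ with $k$ up to about
$3N/4$.

\begin{pro}\label{identity}
The $V_N$-valued power series
$$G_v(t)=(1-t)^m\sum_{k\ge0}\sum_{j=0}^{N/2}(-1)^{N/2-k}\,
t^{k+2j}(1+t)^{N/2-j}\,D^{(j)}x_k(v)[N-2j]$$
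is a polynomial. It satisfies
$$G_v(t)=t^{3N/2+2m}G_v(1/t)\qquad\hbox{and}\qquad G_v(1)=2^{N/2}v.$$
\end{pro}
\begin{proof}
Put
$$P(z_1,z_2)=(z_1z_2)^{N/2+m}(z_1-z_2)^m\,Y(\sigma,z_1)Y(\sigma,z_2)v.$$
By (\ref{sigma}) and locality, $P$ is symmetric in $z_1$ and $z_2$. It
contains no negative powers of $z_2$, and hence none of $z_1$. Counting
weights, we see that its component $P_n$ in $V_n$ is a homogeneous polynomial
of degree $(n+N)/2+2m$. By associativity and (\ref{sigma}),
\begin{equation}\label{diag}
P(z,z)=z^{N+2m}\,Y(\sigma(m-1)\sigma,z)v=z^{N+2m}v.
\end{equation}

Now set $s=(z_1^2+z_1z_2+z_2^2)/(z_1+z_2)$, and let $Q$ be the component in
$V_N$ of $(z_1+z_2)^{N/2}e^{-sD}P$. Explicitly,
$$Q(z_1,z_2)=(z_1+z_2)^{N/2}\sum_{j=0}^{N/2}(-s)^jD^{(j)}P_{N-2j}(z_1,z_2).$$
This is a symmetric homogeneous polynomial of degree $3N/2+2m$, and
$Q(1,1)=2^{N/2}v$ by (\ref{diag}). It remains to show that $Q(1,t)=G_v(t)$.
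By (\ref{skew}),
$$P(1,t)=(1-t)^m\sum_{k\ge0}t^k\,e^{D}\sum_{n\ \mathrm{even}}
(-1)^{n/2-k}x_k(v)[n].$$
At $(z_1,z_2)=(1,t)$ we have $1-s=-t^2/(1+t)$. So applying
$(1+t)^{N/2}e^{-sD}$ and taking the component in $V_N$ gives $G_v(t)$.
\end{proof}

\begin{pro}\label{step}
Let $N$ be even with $N\ge c/2+6$, and suppose that $V_{R,n}$ is unimodular
for $n\le N-2$. Then $V_{R,N}$ is unimodular and is contained in $C(V_R)$.
\end{pro}
\begin{proof}
Let $\E\subset\mathrm{End}\,V_N$ be the $R$-span of the maps
$v\mapsto(v,u)u'$ with $u\in\widehat V_N$ and $u'\in C(V_R)_N$. We first show
that
\begin{equation}\label{inE}
\big(v\mapsto D^{(j)}x_k(v)[N-2j]\big)\in\E\qquad\hbox{if }k+2j\le N-2.
\end{equation}
For such $k$ the module $U_{R,k}$ is unimodular. Applying the orthogonal
projection $(1+g)/2$, we find $f_i,f^i\in U_{R,k}\cap U^+$ with
$x=\sum_i(x,f_i)f^i$ for all $x\in U_k^+$. Let $u_i$ be the component of
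$Y(\sigma,1)f_i$ in $V_N$. By (\ref{skew}) and Lemma \ref{comp}, we have
$u_i\in\widehat V_N$. By Lemma \ref{adjoint}, we have
$(x_k(v),f_i)=(v,u_i)$. Hence
$$D^{(j)}x_k(v)[N-2j]=\sum_i(v,u_i)\,D^{(j)}f^i[N-2j].$$
Since $N-2j>k$, Lemmas \ref{comp} and \ref{stable} give
$D^{(j)}f^i[N-2j]\in C(V_R)_N$. This proves (\ref{inE}).

Write $G_v(t)=\sum_lG_l(v)t^l$ with $G_l\in\mathrm{End}\,V_N$. By
(\ref{inE}), $G_l\in\E$ for $l\le N-2$. By Proposition \ref{identity},
$G_l=G_{3N/2+2m-l}$. The hypothesis $N\ge4m+6$ says that $3N/2+2m\le2N-3$, so
one of these two indices is always at most $N-2$. Thus every $G_l$ lies in
$\E$, and so does $\mathrm{id}=2^{-N/2}\sum_lG_l$.

In other words, there are $e_i\in\widehat V_N$ and $e^i\in C(V_R)_N$ such
that $v=\sum_i(v,e_i)e^i$ for all $v\in V_N$. Taking $v\in\widehat V_N$ and
using Lemma \ref{hat}, we get $\widehat V_N\subset C(V_R)_N$. Therefore
$\widehat V_N=V_{R,N}=C(V_R)_N$, and the same identity shows that $V_{R,N}$
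is unimodular.
\end{proof}

We now drop the assumption on $c$.

\begin{proof}[Proof of Theorem \ref{unimod}]
Choose $\Lambda=E_8$ or $E_8\oplus E_8$ so that the central charge
$\tilde c$ of $\widetilde V=V\otimes V_\Lambda$ is divisible by $16$. Let
$\widetilde V_R$ be the tensor product of $V_R$ with the form in Lemma
\ref{lattice}. The number $d$ is even, and $d+2\ge\tilde c/2+6$.

Let $N\ge d+2$ be even, and assume by induction that $V_{R,n}$ is unimodular
for $n\le N-2$. The same then holds for $\widetilde V_R$. By Proposition
\ref{step}, $\widetilde V_{R,N}$ is unimodular and is contained in
$C(\widetilde V_R)$.

Let $w\in V_\Lambda$ be either $\1$ or $\alpha(-1)\1$ for a root $\alpha$.
Then $(w,w)$ is a unit of $R$. Define $q:\widetilde V\to V$ by
$q(a\otimes b)=(w,w)^{-1}(b,w)a$. It maps $\widetilde V_R$ to $V_R$. It also
maps $C(\widetilde V_R)$ to $C(V_R)$. Indeed, for $k\ge2$ the vector
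$(a\otimes b)(-k)(a'\otimes b')$ is a sum of terms $a(i)a'\otimes b(j)b'$
with $i\le-2$ or $j\le-2$, and in the second case $b(j)b'$ has no component
of weight less than $2$.

Put $n=N-\wt(w)$. For $v\in V_{R,n}$ we obtain $v=q(v\otimes w)\in C(V_R)$.
Next let $e_i,e^i\in\widetilde V_{R,N}$ be as in Definition \ref{form}. For
every $v\in V_n$, applying $q$ to
$v\otimes w=\sum_i(v\otimes w,e_i)e^i$ gives
$$v=(w,w)\sum_i(v,q(e_i))\,q(e^i).$$
So $V_{R,n}$ is unimodular. The two choices of $w$ give $n=N$ and $n=N-1$,
which completes the induction.
\end{proof}

\section{Main Results}\label{S4}
In Sections \ref{S4.1} and \ref{S4.2}, $V$ is holomorphic of central charge
$c$, and $d=c/2+12$.

\subsection{The Form $V_R$}\label{S4.1}
Let $B$ be a homogeneous basis of $V_1\oplus\dots\oplus V_d$. By a
{\it standard monomial} we mean a vector $a^1(-n_1)\cdots a^r(-n_r)\1$ with
$r\ge0$, $a^i\in B$ and $n_i\ge1$. Theorem \ref{unimod} for $R=\C$ shows that
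$B$ and $\1$ span $V$ modulo $C(V)$. Hence the standard monomials span $V$,
by \cite[Proposition 8]{GN}. Also $B\subset O(V)$ by Lemma \ref{zhu}.

Let $R$ be a subring of $\C$ containing $1/d!$ and the following finitely
many numbers:
\begin{enumerate}
\item[(i)] the coefficients in one expression of each $a(j)b$ ($a,b\in B$,
$j\ge0$) as a combination of standard monomials of the same weight;
\item[(ii)] the coordinates, in the basis $B\cup\{\1\}$, of $\omega$, of the
dual basis of $B$, of the standard monomials of weight at most $d$, and of
the coefficients of $\Gamma(\rho)a$ for $a\in B$;
\item[(iii)] the coefficients in one expression of each $a\in B$ as a
combination of vectors $u\circ_kv$, with $u,v$ standard monomials.
\end{enumerate}
Let $V_R$ be the $R$-span of the standard monomials.

\begin{pro}\label{exist}
$V_R$ is a unimodular $R$-form. Moreover $V_{R,n}\subset C(V_R)$ for $n>d$,
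and $V_R=R\1+O(V_R)$.
\end{pro}
\begin{proof}
Let $S_l$ be the $R$-span of all vectors $a^1(n_1)\cdots a^r(n_r)\1$ with
$a^i\in B$, $n_i\in\Z$ and $\sum_i\wt(a^i)\le l$. By the iterate formula,
$u(n)S_{l'}\subset S_{l+l'}$ for $u\in S_l$. By (i), we have
$a(j)b\in S_{\wt(a)+\wt(b)-1}$ for $a,b\in B$ and $j\ge0$. So interchanging
two adjacent factors in a spanning vector of $S_l$ changes it by an element
of $S_{l-1}$. Moving the factors with $n_i\ge0$ to the right and using
induction on $l$, we obtain $S_l\subset V_R$. Thus $V_R=\bigcup_lS_l$ is
closed under all products and is generated by $B$.

By (ii), $V_R$ is an $R$-form which is unimodular in weights at most $d$.
Theorem \ref{unimod} now gives the first two assertions. The vector
$a\circ_kb$ equals $a(-k)b$ up to terms of lower weight, so $V_R$ is spanned
by $B$ and $\1$ modulo $O(V_R)$. Finally $B\subset O(V_R)$ by (iii).
\end{proof}

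\subsection{Proof of the rationality of $V_F$}\label{S4.2}
Let $V_R$ be as in Proposition \ref{exist}, and let $R\to F$ be a
homomorphism to a field. The integers $1,\dots,d$ are nonzero in $F$. The
following proposition is the analogue of the statement $L(-1)M^{(0)}=0$ in
\cite{A}. In the terminology of \cite{Li}, it says that every lowest weight
vector is vacuum-like.

\begin{pro}\label{vacuum}
Let $M$ be an admissible $V_F$-module and $u\in\Omega(M)$. Then $a(j)u=0$
for all $a\in V_F$ and $j\ge0$. The map $V_F\to M$, $a\mapsto a(-1)u$, is a
module homomorphism.
\end{pro}
\begin{proof}
We first prove that $a(j)u=0$ whenever $j\ge0$ and the degree
$e=\wt(a)-j-1$ is less than $d$. For $e<0$ this is the definition of
$\Omega(M)$, and for $e=0$ it is Lemma \ref{zhu}. Let $0<e<d$, assume the
claim in smaller degrees, and put $x=a(j)u$. If $b(i)$ has negative degree,
then $i\ge0$, and
$$b(i)x=a(j)b(i)u+\sum_{l=0}^{i}\binom il(b(l)a)(i+j-l)u=0$$
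by induction. So $x\in\Omega(M)$, and Lemma \ref{zhu} gives
$L(0)x=L(0)u=0$. Hence $ex=[L(0),a(j)]u=0$, and $x=0$.

In particular the first assertion holds when $\wt(a)\le d$. A vector of
weight $n>d$ is a sum of vectors $a(-k)b$ with $\wt(a),\wt(b)<n$. For
$j\ge0$, every term in the iterate formula for $(a(-k)b)(j)u$ contains
$b(j+i)u$ or $a(i)u$ with $i\ge0$. So the first assertion follows by
induction on the weight. The iterate formula now reduces to
$(a(n)b)(-1)u=a(n)b(-1)u$, which is the second assertion.
\end{proof}

Applying this to the contragredient module, we can split off the lowest
degree. The inverse of the bilinear form plays here the role that the strong
identity elements play in \cite{DGK}.

\begin{pro}\label{split}
For every admissible $V_F$-module $M$, the homomorphism
$$\iota:V_F\otimes M_0\to M,\qquad a\otimes u\mapsto a(-1)u,$$
is injective, and its image has a graded complementary submodule.
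\end{pro}
\begin{proof}
Since $V_R$ is unimodular, the weight $n$ space of $V_F$ has dual bases
$\{e_i\}$ and $\{e^i\}$. Define $\pi:M\to V_F\otimes M_0$ by
$$\pi(x)=\sum_ie^i\otimes e_i^\dagger x\qquad(x\in M_n).$$
For $\lambda\in M_0^*$, put $\pi_\lambda=(\mathrm{id}\otimes\lambda)\pi$.
For $a$ of weight $n$ we have
$$(a,\pi_\lambda(x))=\lambda(a^\dagger x)=\langle a(-1)\lambda,x\rangle.$$
Thus $\pi_\lambda$ is the transpose of the map $V_F\to M'$,
$a\mapsto a(-1)\lambda$. That map is a homomorphism by Lemma \ref{dual} and
Proposition \ref{vacuum}. Hence every $\pi_\lambda$ is a homomorphism, and so
is $\pi$. The composite $\pi\iota$ is the identity on the generating subspace
$\1\otimes M_0$, so it is the identity. Therefore $\ker\pi$ is the required
complement.
\end{proof}

\begin{thm}\label{main}
Let $V$ be a holomorphic vertex operator algebra. There are a finitely
generated subring $R\subset\C$ and a unimodular $R$-form $V_R$ such that the
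following hold for every homomorphism from $R$ to a field $F$:

$(1)$ $V_F$ is simple, has the same graded dimension as $V$, and
$V_F/C(V_F)$ is finite dimensional.

$(2)$ Every admissible $V_F$-module is a direct sum of copies of $V_F$, with
shifted gradings. In particular $V_F$ is rational and holomorphic.
\end{thm}
\begin{proof}
Take the smallest ring $R$ allowed in Section \ref{S4.1}. Let $x\in V_F$ be
nonzero, with component $x_n$ of highest weight. Choose $a$ of weight $n$
with $(a,x_n)=1$. Then $a^\dagger x=\1$ by (\ref{dagger}), so $V_F$ is an
irreducible module over itself. The rest of (1) is contained in Proposition
\ref{exist}.

By Proposition \ref{split}, an admissible module $M=K^0$ decomposes as
$(V_F\otimes K^0_0)\oplus K^1$, where $K^1$ vanishes in degree $0$. Shifting
the grading and repeating, we get $K^n=(V_F\otimes K^n_n)\oplus K^{n+1}$,
where $K^{n+1}$ vanishes in degrees at most $n$. Hence
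$M=\bigoplus_nV_F\otimes K^n_n$, which proves (2).
\end{proof}

A finitely generated subring of $\C$ has residue fields of all but finitely
many prime characteristics, so the theorem applies to almost all primes. The
next corollary shows that the choice of the form does not matter.

\begin{cor}\label{any}
Let $K\subset\C$ be a number field with ring of integers $\mathcal O$. Let
$X=\bigoplus_nX_n$ be a graded $\mathcal O$-submodule of a holomorphic vertex
operator algebra $V$ which contains $\1$ and is closed under all products.
Suppose that $\omega\in KX$, and that each $X_n$ is finitely generated with
$\C\otimes_{\mathcal O}X_n=V_n$. Then there is an integer $N\ge1$ such that
$X[1/N]$ is a unimodular form, and $X/\mathfrak pX$ is simple, rational and
holomorphic for every maximal ideal $\mathfrak p$ of $\mathcal O$ not
dividing $N$.
\end{cor}
\begin{proof}
Choose $B\subset X$ in Section \ref{S4.1}. The numbers in (i)--(iii) solve
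linear equations over $K$, so they can be taken in $K$. Hence we may take
$R=\mathcal O[1/N]$, with $N$ so large that also $RX_0=R\1$. Then
$V_R\subset RX$. By (\ref{dagger}) we have $(V_R,RX)\subset R$, and so
$RX=V_R$ by (\ref{selfdual}). The proof of Theorem \ref{main} applies to this
ring $R$.
\end{proof}

\subsection{The Virasoro Minimal Models}\label{S4.3}
Finally we show that ``holomorphic'' cannot be weakened to ``rational and
$C_2$-cofinite''. Let $r,s\ge2$ be coprime integers, and let $V=L(c,0)$ with
$c=1-6(r-s)^2/rs$. This vertex operator algebra is rational \cite{Wa}. For a
prime $p\nmid6rs$, let $R=\Z_{(p)}$, let $V_R$ be the $R$-span of the vectors
$L(-n_1)\cdots L(-n_k)\1$, and put $\overline V=V_R/pV_R$.

\begin{thm}\label{minimal}
Suppose that $\{r,s\}$ is not $\{2,3\}$, $\{3,4\}$ or $\{3,10\}$. Then for a
set of primes $p$ of positive density, $\overline V$ is neither simple nor
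rational.
\end{thm}
\begin{proof}
After interchanging $r$ and $s$, we may assume that
$s\notin\{2,3,4,6,10\}$. Let $j$ be $(s+1)/2$, $s/2+1$ or $s/2+2$, according
as $s$ is odd, $s\equiv0$ or $s\equiv2\pmod4$. Then $j$ is prime to $s$, and
$\xi=j/s$ satisfies $1/2<\xi<2/3$. We consider all large primes $p$ with
$pj\equiv-r\pmod s$. They have positive density by Dirichlet's theorem.

Suppose that $\overline V$ is simple or rational. The radical of its bilinear
form is a graded ideal which does not contain $\1$, and a graded complement
of it would contain $\1$. So the radical is zero in either case, and
(\ref{selfdual}) holds for all $n$.

Put $t=r/s$ and $h=(3t-2)/4$. Then $L(c,h)$ is a self-dual $V$-module. Let
$\phi$ be its lowest weight vector, and let $\mathcal Y$ be the intertwining
operator $L(c,h)\times L(c,h)\to V$, normalized so that
$$\mathcal Y(\phi,z)\phi=z^{-2h}\sum_{n\ge0}\psi_nz^n,\qquad
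\psi_n\in V_n,\quad\psi_0=\1.$$
Since $L(k)\psi_n=(n-k+(k-1)h)\psi_{n-k}$ for $k\ge1$, we have
$(\psi_n,V_R)\subset R$. Hence $\psi_n\in V_R$ and $(\psi_n,\psi_n)\in R$.
On the other hand, $z^{-2h}\sum_n(\psi_n,\psi_n)z^n$ is a four-point function
of $\phi$, which has a null vector at level two. The differential equation of
\cite{BPZ} gives
$$\sum_{n\ge0}(\psi_n,\psi_n)z^n=(1-z)^{-2h}
\sum_{n\ge0}\frac{(1-t)_n(2-3t)_n}{(2-2t)_n\,n!}\,z^n,$$
where $(x)_n=x(x+1)\cdots(x+n-1)$. As $(1-z)^{2h}\in R[[z]]$, every
coefficient of the last sum must lie in $R$.

For large $p$, the least positive integers congruent to $t$, $2t$ and $3t$
modulo $pR$ are
$$i_1=t+p\xi,\qquad i_2=2t+p(2\xi-1),\qquad i_3=3t+p(3\xi-1),$$
and $2\le i_2<\min(i_1,i_3)$. Take $n=i_2-1$. Then $(2-2t)_n$ is divisible by
$p$, while $(1-t)_n$ and $(2-3t)_n$ are units of $R$. So the coefficient of
$z^n$ is not in $R$, a contradiction.
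\end{proof}

\begin{rem}{\rm
The pair $\{2,3\}$ gives $V=\C$, and $\{3,4\}$ gives $L(1/2,0)$, which is
treated in \cite{DR2}. We make no claim for $\{3,10\}$, nor about the
rationality of the simple quotient of $\overline V$. In the holomorphic case
we do not bound the excluded primes in terms of $c$ alone, and the method
says nothing at the prime $2$.}
\end{rem}

\begin{thebibliography}{DGK}

\bibitem[A]{A}
T. Abe, The charge conjugation orbifold $V_{\Z\alpha}^+$ is rational when
$\langle\alpha,\alpha\rangle/2$ is prime, arXiv preprint (2001).

\bibitem[BDM]{BDM}
K. Barron, C. Dong and G. Mason, Twisted sectors for tensor product vertex
operator algebras associated to permutation groups, {\it Commun. Math. Phys.}
{\bf227} (2002), 349--384.

\bibitem[BPZ]{BPZ}
A. Belavin, A. Polyakov and A. Zamolodchikov, Infinite conformal symmetry in
two-dimensional quantum field theory, {\it Nucl. Phys. B} {\bf241} (1984),
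333--380.

\bibitem[B1]{B1}
R. Borcherds, Vertex algebras, Kac--Moody algebras, and the Monster,
{\it Proc. Natl. Acad. Sci. USA} {\bf83} (1986), 3068--3071.

\bibitem[B2]{B2}
R. Borcherds, Modular moonshine III, {\it Duke Math. J.} {\bf93} (1998),
129--154.

\bibitem[BR]{BR}
R. Borcherds and A. Ryba, Modular moonshine II, {\it Duke Math. J.} {\bf83}
(1996), 435--459.

\bibitem[C]{C}
S. Carnahan, A self-dual integral form of the Moonshine module, {\it SIGMA}
{\bf15} (2019), 030.

\bibitem[DGK]{DGK}
C. Damiolini, A. Gibney and D. Krashen, Conformal blocks on smoothings via
mode transition algebras, arXiv:2307.03767.

\bibitem[DG]{DG}
C. Dong and R. L. Griess, Integral forms in vertex operator algebras which
are invariant under finite groups, {\it J. Algebra} {\bf365} (2012),
184--198.

\bibitem[DLR]{DLR}
C. Dong, C. H. Lam and L. Ren, Modular framed vertex operator algebras,
arXiv preprint (2017).

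\bibitem[DM]{DM}
C. Dong and G. Mason, Holomorphic vertex operator algebras of small central
charge, {\it Pacific J. Math.} {\bf213} (2004), 253--266.

\bibitem[DR1]{DR1}
C. Dong and L. Ren, Representations of vertex operator algebras over an
arbitrary field, {\it J. Algebra} {\bf403} (2014), 497--516.

\bibitem[DR2]{DR2}
C. Dong and L. Ren, Vertex operator algebras associated to the Virasoro
algebra over an arbitrary field, {\it Trans. Amer. Math. Soc.} {\bf368}
(2016), 5177--5196.

\bibitem[EMS]{EMS}
J. van Ekeren, S. M\"oller and N. Scheithauer, Construction and
classification of holomorphic vertex operator algebras, {\it J. Reine Angew.
Math.} {\bf759} (2020), 61--99.

\bibitem[FGM]{FGM}
C. Franc, T. Gannon and G. Mason, On unbounded denominators and
hypergeometric series, {\it J. Number Theory} {\bf192} (2018), 197--220.

\bibitem[FB]{FB}
E. Frenkel and D. Ben-Zvi, ``Vertex Algebras and Algebraic Curves'', second
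edition, Amer. Math. Soc., Providence, 2004.

\bibitem[FHL]{FHL}
I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex
operator algebras and modules, {\it Mem. Amer. Math. Soc.} {\bf104} (1993).

\bibitem[GN]{GN}
M. Gaberdiel and A. Neitzke, Rationality, quasirationality and finite
$W$-algebras, {\it Commun. Math. Phys.} {\bf238} (2003), 305--331.

\bibitem[G]{G}
C. Griffin, Modular Zhu algebra theory and Virasoro vertex algebras,
arXiv:2607.05584.

\bibitem[H]{H}
Y.-Z. Huang, ``Two-Dimensional Conformal Geometry and Vertex Operator
Algebras'', Progress in Math., Vol. 148, Birkh\"auser, Boston, 1997.

\bibitem[La]{La}
C.-J. Lai, On Weyl modules over affine Lie algebras in prime characteristic,
{\it Transform. Groups} {\bf21} (2016), 1123--1153.

\bibitem[Li]{Li}
H.-S. Li, Symmetric invariant bilinear forms on vertex operator algebras,
{\it J. Pure Appl. Algebra} {\bf96} (1994), 279--297.

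\bibitem[LM]{LM}
H.-S. Li and Q. Mu, Symmetric invariant bilinear forms on modular vertex
algebras, {\it J. Algebra} {\bf513} (2018), 435--465.

\bibitem[St]{St}
J. Sturm, On the congruence of modular forms, in Lecture Notes in Math.,
Vol. 1240, pp. 275--280, Springer, Berlin, 1987.

\bibitem[Wa]{Wa}
W. Wang, Rationality of Virasoro vertex operator algebras, {\it Int. Math.
Res. Not.} (1993), 197--211.

\bibitem[Wi]{Wi}
E. Witten, Three-dimensional gravity revisited, arXiv:0706.3359.

\bibitem[Z]{Z}
Y.-C. Zhu, Modular invariance of characters of vertex operator algebras,
{\it J. Amer. Math. Soc.} {\bf9} (1996), 237--302.

\end{thebibliography}
\end{document}
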